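\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\title[Rouquier dimension in positive characteristic]{On the Rouquier dimension of smooth varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{mthm}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\res}{res}
\newcommand{\id}{\mathrm{id}}
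\newcommand{\can}{\mathrm{can}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}

\begin{document}

\begin{abstract}
Let $X$ be a smooth separated scheme of finite type over a field of positive characteristic.
We prove that the bounded derived category of coherent sheaves on $X$ has Rouquier dimension $\dim X$.
This settles Orlov's conjecture in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Rouquier \cite{Ro} defined the dimension of a triangulated category.
For a smooth quasi-projective scheme $X$ of dimension $n$ over a field, he showed that the bounded derived category $\Db(X)$ of coherent sheaves satisfies
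$$n\leq \dim\Db(X)\leq 2n.$$
Orlov proved that the first inequality is an equality for curves, and conjectured that it always is \cite[Conjecture 10]{Or}.

The conjecture has been verified for affine and quasi-affine schemes \cite{Ro,Ol}, for toric varieties \cite{FH,HHL}, and for several other families \cite{BF,BFK,Pi,BC}.
For arbitrary smooth projective varieties, the best bound that we know in the literature is still $2n$; see \cite{LP,La} for recent accounts.

At the other extreme, Yoshiwaki \cite{Yo} proved that a selfinjective algebra over an algebraically closed field is representation-finite if its stable category has dimension zero.
His idea is to read dimension zero as the finiteness of the set of shift orbits of indecomposable objects, and then to compare the Serre functor with the shift.

In this paper we bound a dimension from above, using the first of these ingredients in one step.
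Our main theorem (see Theorem~\ref{main}) is as follows.

\begin{mthm}
Let $X$ be a smooth connected separated scheme of finite type and of dimension $n\geq 2$ over an algebraically closed field of characteristic $p>0$.
Then $\Db(X)=\langle G\rangle_{n+1}$ for some object $G$.
\end{mthm}

Orlov's conjecture in positive characteristic follows (see Corollary~\ref{orlov}).

\begin{cor}
If $X$ is a smooth separated scheme of finite type over a field of positive characteristic, then $\dim\Db(X)=\dim X$.
\end{cor}

There is no restriction on $p$. We do not assume that $X$ lifts to characteristic zero or has a smooth compactification.

In the proof, we realize an autoequivalence of $\Db(X)$ as a direct summand of a functor that factors through complexes over a skew polynomial ring
$A=k[[y]][z_1,\dots,z_n;\gamma]$.
The cohomology of all complexes that occur is killed by one power $y^e$.
Over $k[[y]]$, such complexes have only finitely many shift orbits of indecomposable summands.
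So the variable $y$ costs no cone, and the variables $z_i$ cost $n$.

The splitting comes from a single object over $\cO_X\otimes A$, together with a morphism comparing its Serre twist with its shift.
We find this pair as a first order deformation, by trace methods in algebraic $K$-theory.
Two obstructions arise: a Hochschild class of $X$ must be lifted to topological Hochschild homology, and the lift must be compatible with the Frobenius.
We remove both by building $A$ from two automorphisms of $k[[y]]$ that commute in characteristic $p$ but whose lifts fail to commute modulo $p^2$.

Several ideas are borrowed.
Categories of dimension zero were used to save a cone in \cite{BFK} and \cite{Pi}.
The description of first order deformations of $K$-classes by local cohomology goes back to Bloch \cite{Bl} and Green--Griffiths \cite{GG}.
The link between square-zero extensions and twisted endomorphisms is due to Dundas--McCarthy \cite{DM}.
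The relation between liftability and torsion for the B\"okstedt element appears in Mathew's account \cite{Ma} of Kaledin's degeneration theorem.
From \cite{Yo} we take the reading of dimension zero in terms of shift orbits; its theorem is not needed.

\section{Rouquier dimension}

Let $\cI$ be a class of objects in a triangulated category $\cT$.
Write $\langle\cI\rangle_1$ for its closure under shifts, finite direct sums and direct summands.
For $m\geq1$, let $\langle\cI\rangle_{m+1}$ consist of the direct summands of the objects $F$ that lie in a triangle
$F'\to F\to F''\to F'[1]$ with $F'\in\langle\cI\rangle_m$ and $F''\in\langle\cI\rangle_1$.

\begin{definition}
The {\it dimension} $\dim\cT$ is the infimum of the integers $m\geq0$ for which $\cT=\langle G\rangle_{m+1}$ for some object $G$.
\end{definition}

The lower bound and the case of curves are known.

\begin{proposition}[Rouquier {\cite[7.17]{Ro}}]\label{lower}
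If $X$ is a reduced separated scheme of finite type over a field, then $\dim\Db(X)\geq\dim X$.
\end{proposition}

\begin{theorem}[Orlov \cite{Or}]\label{curves}
If $X$ is a smooth quasi-projective curve over a field, then $\dim\Db(X)=1$.
\end{theorem}

If $\cT$ has arbitrary direct sums, we write $\Add G$ for the class of all direct sums of shifts of $G$.
The next result allows us to use infinite sums when we build a compact object.

\begin{proposition}[Bondal--Van den Bergh {\cite[Proposition 2.2.4]{BV}}]\label{compact}
Let $F$ and $G$ be compact objects of a triangulated category with arbitrary direct sums.
If $F\in\langle\Add G\rangle_m$, then $F\in\langle G\rangle_m$.
\end{proposition}

We apply this to the derived category $\Dqc(X)$ of quasi-coherent sheaves.
When $X$ is smooth, separated and of finite type, its compact objects form $\Db(X)$.

Finally, we record the finiteness of shift orbits that we need (compare \cite[Lemma 3.1]{Yo}).

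\begin{lemma}\label{orbits}
Let $k$ be a field and $R=k[[y]]$.
A complex of $R$-modules whose cohomology is killed by $y^e$ is isomorphic in the derived category to a direct sum of shifts of the modules $R/(y^a)$, $1\leq a\leq e$.
\end{lemma}

\begin{proof}
Since $R$ is hereditary, the complex is the direct sum of its shifted cohomology modules.
These are modules over the representation-finite selfinjective algebra $k[y]/(y^e)$, over which every module is a direct sum of cyclic modules.
\end{proof}

\section{Main results}

Until the end of the proof of Theorem~\ref{main}, $k$ is an algebraically closed field of characteristic $p>0$, and $n\geq2$.
Algebras and bimodules are over $k$, and modules are right modules unless otherwise stated.
Tensor products and functors between derived categories are derived, and $\otimes$ means $\otimes_k$.

For a dg algebra $C$ and a dg bimodule $M$, we write $\HH(C,M)$ for the Hochschild complex over $k$, and $\THH(C,M)$ for topological Hochschild homology.
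Subscripts denote homotopy groups, and we omit $M$ when $M=C$.
Put $H=\THH(k)$, and let $\T$ be the circle group.
We use the following known facts.

\begin{enumerate}
\item[(T1)]
$\THH(C,M)$ is an $H$-module, functorially in the pair $(C,M)$.
There are natural equivalences of $H$-modules
\begin{align*}
\THH(C,M)\otimes_Hk&\simeq\HH(C,M),\\
\THH(C\otimes D,M\otimes N)&\simeq\THH(C,M)\otimes_H\THH(D,N),\\
\THH(C,U\otimes_DV)&\simeq\THH(D,V\otimes_CU),
\end{align*}
where $U$ is a $(C,D)$-bimodule and $V$ is a $(D,C)$-bimodule.
The map $\THH(C)\to\HH(C)$ is $\T$-equivariant, and the $\T$-action on $\HH(C)$ induces Connes' operator $B$.
These are formal properties of the cyclic bar construction; see \cite{BM,NS,Lo}.

\item[(T2)]
We have $\pi_*H=k[\sigma]$, where $\sigma$ is the image of a generator of $\THH_2(\Fp)$ (B\"okstedt; see \cite{HM}).
The spectrum $\THH(C)$ is an $H$-module in cyclotomic spectra, and the Frobenius $\varphi\colon H\to H^{tC_p}$ sends $\sigma$ to a unit \cite[\S IV.2 and Corollary IV.4.13]{NS}.

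\item[(T3)]
For a bounded below $H$-module $Y$ in cyclotomic spectra, there is a fibre sequence
$$\TC(Y)\longrightarrow Y^{h\T}\xrightarrow{\ \varphi^{h\T}-\can\ }(Y^{tC_p})^{h\T},$$
where $\can$ is induced by $Y^{hC_p}\to Y^{tC_p}$ \cite[Corollary 1.5]{NS}.
The other primes do not contribute, since they act invertibly on $Y$.

\item[(T4)]
Nonconnective $K$-theory, $\THH$ and $\TC$ are localizing invariants.
The composite $K_0(C)\to\TC_0(C)\to\THH_0(C)\to\HH_0(C)$ sends a perfect module to the class of its identity \cite{BM,BGT}.
The fibre $\Kinv$ of $K\to\TC$ sends every surjection of rings with nilpotent kernel to an equivalence \cite[Theorem 7.0.0.2]{DGM}; see also \cite[\S3]{LT}.

\item[(T5)]
Let $A$ be a ring and $Q$ a bimodule.
Make $Q^*=\Hom_\Z(Q,\Q/\Z)$ a bimodule by $(arb)(q)=r(bqa)$.
Then $\Hom_\Z(\THH_2(A,Q),\Q/\Z)$ is the group of square-zero ring extensions of $A$ by $Q^*$, naturally in $(A,Q)$.
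Indeed, $\THH_*$ is Mac Lane homology \cite{PW}, its dual is Mac Lane cohomology with coefficients in $Q^*$, and the latter classifies such extensions in degree two \cite[Chapter 13]{Lo}.
\end{enumerate}

Let $E$ be a perfect $C$-module and put $E^\vee=\RHom_C(E,C)$.
Then $E^\vee\otimes E$ is a $C$-bimodule, and $\HH_0(C,E^\vee\otimes E)=\End(E)$.
A morphism $\xi\colon E\to E\otimes_CM[j]$ gives a morphism of bimodules
$$e_\xi\colon E^\vee\otimes E\xrightarrow{\ 1\otimes\xi\ }E^\vee\otimes E\otimes_CM[j]\xrightarrow{\ \mathrm{ev}\otimes1\ }M[j].$$
The {\it class} $[\xi]\in\HH_0(C,M[j])=\HH_{-j}(C,M)$ is the image of $\id_E$ under $e_\xi$.

We first give a condition under which an element of $\HH_{-1}(C,M)$ is the class of a single morphism.
Let $C'=C\oplus M$ be the trivial square-zero extension, with projections $\rho\colon C'\to C$ and $\delta\colon C'\to M$.
We write $\iota$ for the maps induced by the inclusion of pairs $(C,M)\to(C',C')$.

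\begin{lemma}\label{deform}
Let $a\in\HH_{-1}(C,M)$.
Suppose that $B\iota(a)=[\id_{E'}]$ for a perfect $C'$-module $E'$, and put $E=E'\otimes_{C'}C$.
Then $a=[\xi]$ for some $\xi\colon E\to E\otimes_CM[1]$.
\end{lemma}

\begin{proof}
Let ${}_\rho C'$ be $C'$ with its usual right action and with the left action through $C'\xrightarrow{\rho}C\subset C'$.
The exact sequence of $C'$-bimodules
$$0\to M\to{}_\rho C'\to C\to0$$
gives a morphism of $C'$-bimodules $\psi\colon C'\xrightarrow{\rho}C\to M[1]$. Let $d$ be the composite
$$\HH_0(C')\xrightarrow{\ \psi\ }\HH_{-1}(C',M)\xrightarrow{\ \rho\ }\HH_{-1}(C,M).$$
The morphism $1\otimes\psi\colon E'\to E'\otimes_{C'}M[1]=E\otimes_CM[1]$ is adjoint to a morphism $\xi_0\colon E\to E\otimes_CM[1]$ of $C$-modules.
By the naturality of classes, $d[\id_{E'}]=[\xi_0]$.

We compute $d$ on normalized Hochschild chains by lifting the coefficient along $C\subset{}_\rho C'$.
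Only the first face map fails to commute with this lifting. Hence
$$d(c_0[c_1|\cdots|c_r])=\pm\rho(c_0)\delta(c_1)[\rho c_2|\cdots|\rho c_r],$$
with a sign depending only on the degree of $c_0$.
For $m\in M$ and $c_i\in C$, the chain $B(m[c_1|\cdots|c_r])$ is $1[m|c_1|\cdots|c_r]$ plus terms of the form $\pm1[c_i|\cdots]$, and $d$ kills the latter terms.
Thus $dB\iota=\pm\id$, and $a=[\pm\xi_0]$.
\end{proof}

Call the pair $(C,M)$ {\it admissible} if $\THH(C)$ and $\THH(C')$ are bounded below and $\Kinv(C')\to\Kinv(C)$ is an equivalence.

\begin{lemma}\label{realize}
Let $(C,M)$ be admissible, and let $a\in\THH_{-1}(C,M)$ satisfy $\sigma a=0$.
Then the image $\bar a\in\HH_{-1}(C,M)$ equals $[\xi]$ for some perfect $C$-module $E$ and some $\xi\colon E\to E\otimes_CM[1]$.
\end{lemma}

\begin{proof}
Let $Y$ be the fibre of $\THH(C')\to\THH(C)$.
Since $\rho$ has a section, $\pi_*Y$ is the kernel of $\THH_*(C')\to\THH_*(C)$.
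So $c=\iota(a)$ lies in $\pi_{-1}Y$, and $\sigma c=0$.
By (T2) we get $\varphi(\sigma)\varphi(c)=0$, and hence $\varphi(c)=0$ in $\pi_{-1}Y^{tC_p}$.

We recall the transfer.
If $W$ is a spectrum with $\T$-action, an element $v\in\pi_{-1}W$ extends to an equivariant map $\Sigma^{-1}\T_+\to W$.
The source is coinduced from the sphere spectrum, so its homotopy fixed points form the sphere spectrum.
We obtain an element $\tau(v)\in\pi_0W^{h\T}$, which is additive in $v$ and natural in $W$.
Its image in $\pi_0W$ is $\pm Bv$ modulo multiples of $\eta v$, where $\eta$ is the Hopf element.
On $H$-modules $\eta$ acts as zero, because $\pi_1H=0$.

Now $\varphi^{h\T}(\tau c)=\tau(\varphi c)=0$.
Moreover $(\Sigma^{-1}\T_+)^{tC_p}=0$, since $\T$ is a finite free $C_p$-complex, and so $\can(\tau c)=0$.
By (T3), $\tau c$ lifts to $\pi_0\TC(Y)$.
By admissibility, $\TC(Y)$ is the fibre of $K(C')\to K(C)$.
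Therefore $B\iota(\bar a)$ lies in the image of $K_0(C')\to\HH_0(C')$.
Every element of $K_0(C')$ is the class of a perfect module, so Lemma~\ref{deform} applies.
\end{proof}

Next we construct an algebra that supplies classes killed by $\sigma$.
Put $R=k[[y]]$, and define polynomials in $\Z[y]$ by
$$g_1=y+y^p,\qquad
g_2=\begin{cases}y+y^{p^2}&\text{if }p>2,\\ y+y^8&\text{if }p=2,\end{cases}
\qquad g_3=\dots=g_n=y.$$
Let $\gamma_i$ be the automorphism $f(y)\mapsto f(g_i(y))$ of $R$ and of $k((y))$.
Modulo $p$ the $g_i$ are additive polynomials over $\Fp$, so the $\gamma_i$ commute. In particular
$$g_2(g_1(y))-g_1(g_2(y))=p\,w(y)\quad\text{for some }w\in\Z[y].$$
For $f\in k((y))$, let $\res f$ be the coefficient of $y^{-1}$.
The residue of a differential form does not depend on the uniformizer, and $g_i'\equiv1 \pmod p$.
Hence $\res\gamma_i(f)=\res f$.

\begin{lemma}\label{theta}
There is $\theta\in k((y))$ such that $\gamma_1(\theta)\equiv\gamma_2(\theta)\equiv\theta$ modulo $R$ and $\res(w\theta)=-1$.
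\end{lemma}

\begin{proof}
We use the congruence $(u+v)^{p^r}\equiv(u^{p^{r-1}}+v^{p^{r-1}})^p\pmod{p^2}$.

Suppose that $p>2$, and put $\theta=y^{-p^2-p}+y^{1-3p}$. Modulo $R$ we have
\begin{align*}
\gamma_1(y^{-p^2-p})&=y^{-p^2-p}(1+y^{p^2-p})^{-p-1}\equiv y^{-p^2-p}-y^{-2p},\\
\gamma_1(y^{1-3p})&=y^{1-3p}(1+y^{p-1})(1+y^{p^2-p})^{-3}\equiv y^{1-3p}+y^{-2p}.
\end{align*}
The first line uses $2(p^2-p)\geq p^2+p$.
The second uses $p^2-p\geq3p-1$ if $p\geq5$, and $(1+y^6)^3=1+y^{18}$ if $p=3$.
The automorphism $\gamma_2$ fixes both monomials modulo $R$, because $p^3-p\geq p^2+p$ and $p^2-1\geq3p-1$.
With $h(u,v)=((u+v)^p-u^p-v^p)/p$, we find
$$w\equiv h(y^p,y^{p^2})-h(y,y^{p^2})\pmod p.$$
The term of lowest degree is $-y^{p^2+p-1}$, so $\res(w\theta)=-1$.

Suppose that $p=2$, and put $\theta=y^{-6}+y^{-7}+y^{-10}+y^{-12}$.
Modulo $R$, the map $\gamma_1-1$ sends these four monomials to
$$y^{-4},\qquad y^{-6},\qquad y^{-8}+y^{-6}+y^{-4},\qquad y^{-8},$$
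whose sum is zero.
Also $\gamma_2(y^{-m})=y^{-m}(1+y^7)^{-m}\equiv y^{-m}$ for $m=6,7,10,12$.
Finally $w\equiv y^9+y^{12}\pmod2$, so $\res(w\theta)=1=-1$.
\end{proof}

Let $A=R[z_1,\dots,z_n;\gamma]$ be the skew polynomial ring with relations
$$z_iz_j=z_jz_i,\qquad z_if=\gamma_i(f)z_i\quad(f\in R).$$
Put $t_0=y$ and $t_i=z_i$ for $i\geq1$.
These elements satisfy $t_iA=At_i$, commute up to units, and form a regular sequence with $A/(t_0,\dots,t_n)=k$.
For $J\subset\{0,\dots,n\}$, let $A_J$ be the Ore localization at the $t_i$ with $i\in J$.
All these rings lie in
$$A_\infty=A_{\{0,\dots,n\}}=\bigoplus_{m\in\Z^n}k((y))\,z^m.$$
Let $I$ be the two-sided ideal $Az_1\cdots z_n$, and define an $A$-bimodule by
$$Q=A_\infty\Big/\sum_{|J|=n}IA_J\ =\bigoplus_{m_1,\dots,m_n\leq0}\bigl(k((y))/R\bigr)z^m.$$
Define $\res\colon Q\to k$ by $\res(\sum f_mz^m)=\res f_0$.
Since the $\gamma_i$ preserve residues, we have $\res(aq)=\res(qa)$ for $a\in A$ and $q\in Q$.

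\begin{lemma}\label{torsion}
The $H$-module $k$ is a retract of $\THH(A,Q)$.
\end{lemma}

\begin{proof}
Let $q\in Q$ be the image of $w\theta$, and let $[q]$ be its class in $\THH_0(A,Q)=Q/[A,Q]$.
We first show that $\sigma[q]=0$.

Let $\tilde A$ be any square-zero ring extension of $A$ by $Q^*$.
Choose lifts of $y,z_1,z_2$ to $\tilde A$, and denote them by the same letters.
Then $Q^*$ contains the elements
$$\varepsilon=p\cdot1_{\tilde A},\qquad r_0=z_1z_2-z_2z_1,\qquad r_i=z_iy-g_i(y)z_i\quad(i=1,2).$$
For $f\in\Z[y]$ put $r_i[f]=z_if(y)-f(g_i(y))z_i$. This is additive in $f$, and
\begin{equation}\label{leibniz}
r_i[y^m]=\sum_{j=0}^{m-1}g_i(y)^j\,r_i\,y^{m-1-j}.
\end{equation}
In $\tilde A$ we have
\begin{align*}
z_1z_2y&=z_1r_2+r_1[g_2]z_2+g_2(g_1(y))z_1z_2,\\
z_2z_1y&=z_2r_1+r_2[g_1]z_1+g_1(g_2(y))z_2z_1.
\end{align*}
Subtracting, we obtain the following identity in $Q^*$:
\begin{equation}\label{overlap}
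\begin{split}
\varepsilon\,w(y)z_1z_2={}&\bigl(r_0y-g_1(g_2(y))r_0\bigr)\\
&+\bigl(z_2r_1-r_1[g_2]z_2\bigr)-\bigl(z_1r_2-r_2[g_1]z_1\bigr).
\end{split}
\end{equation}

Evaluate \eqref{overlap} at $q_0=(z_1z_2)^{-1}\theta\in Q$.
The left side gives $\varepsilon(q)$.
The first bracket gives $r_0\bigl(yq_0-q_0g_1(g_2(y))\bigr)$, which is zero because $z_1z_2y=g_1(g_2(y))z_1z_2$ in $A$.
For the second bracket, note that $z_2q_0=z_1^{-1}\theta$ and $(z_1^{-1}\theta)g_1(y)=y(z_1^{-1}\theta)$.
By \eqref{leibniz}, this bracket gives
$$r_1\bigl(q_0z_2-g_2'(y)z_1^{-1}\theta\bigr)=r_1\bigl(z_1^{-1}(\gamma_2^{-1}\theta-\theta)\bigr).$$
This is zero by Lemma~\ref{theta}, since $z_1^{-1}R$ vanishes in $Q$.
The third bracket vanishes in the same way. Hence $\varepsilon(q)=0$.

The element $\sigma[q]$ is the image of $\sigma$ under the map of pairs $(\Fp,\Fp)\to(A,Q)$ given on coefficients by $1\mapsto q$.
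Let $\chi$ be a character of $\THH_2(A,Q)$, and let $\tilde A$ be the extension attached to it by (T5).
The restriction of $\chi$ to $\THH_2(\Fp)$ corresponds to the extension of $\Fp$ obtained from $\tilde A$ by restriction to $\Fp\subset A$ and pushout along evaluation at $q$.
In this ring $p\cdot1=\varepsilon(q)=0$, so the extension splits.
Thus $\chi(\sigma[q])=0$ for every $\chi$, and $\sigma[q]=0$.

By (T2), $k$ is the cofibre of $\sigma\colon\Sigma^2H\to H$.
So $-[q]$ extends to a map of $H$-modules $k\to\THH(A,Q)$.
In the other direction, truncation and the residue give a map of $H$-modules $\THH(A,Q)\to Q/[A,Q]\to k$.
The composite is the identity of $k$, because $\res(-q)=1$.
\end{proof}

We now pass to modules supported at the origin.
For $-1\leq j\leq n$, call a complex $V$ of $A$-modules {\it $j$-torsion} if $V\otimes_AA_{\{i\}}=0$ for $0\leq i\leq j$.
Put $P_j=A/(t_0,\dots,t_j)$.
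It is perfect, being the tensor product of the complexes of bimodules $t_iA\to A$.

The $j$-torsion complexes form the localizing subcategory generated by $P_j$.
To see this, let $j\geq0$, and let $V$ be $j$-torsion with $\RHom_A(P_j,V)=0$.
The complex $\RHom_A(A/t_jA,V)$ is $(j-1)$-torsion and right orthogonal to $P_{j-1}$, so it vanishes by induction.
Then $t_j$ acts bijectively on the cohomology of $V$, and so $V=0$.

Let $P$ be a finite projective resolution of $P_n=k$, let $P^\vee=\Hom_A(P,A)$, and put
$$S=\End_A(P)=P\otimes_AP^\vee,\qquad N=P\otimes_AI\otimes_AP^\vee.$$
Thus $S$ is a dg algebra and $N$ is an $S$-bimodule.

\begin{lemma}\label{retract}
The $H$-module $k[-n-1]$ is a retract of $\THH(S,N)$.
\end{lemma}

\begin{proof}
Put $\Gamma=P^\vee\otimes_SP$. By (T1), $\THH(S,N)\simeq\THH(A,I\otimes_A\Gamma)$.
For any complex $V$, the evaluation $V\otimes_A\Gamma\to V$ is the colocalization onto the $n$-torsion complexes.
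Consider the \v Cech complex of bimodules
$$\check C=\Bigl(A\to\bigoplus_{|J|=1}A_J\to\dots\to A_\infty\Bigr),$$
placed in degrees $0,\dots,n+1$.
It is $n$-torsion, and the cone of $\check C\to A$ is right orthogonal to $P$.
So both maps $\Gamma\leftarrow\check C\otimes_A\Gamma\to\check C$ are isomorphisms in the derived category of bimodules.

In multidegree $m\in\Z^n$, the complex $I\otimes_A\check C$ is the tensor product of $R\to k((y))$ with $n$ further factors.
The $i$th of these is $k\xrightarrow{=}k$ if $m_i\geq1$, and $0\to k$ if $m_i\leq0$.
Hence $I\otimes_A\Gamma\simeq Q[-n-1]$, and we conclude by Lemma~\ref{torsion}.
\end{proof}

Now let $X$ be a smooth connected separated $k$-scheme of finite type and of dimension $n$, with canonical bundle $\omega$.
Choose a compact generator $\cG$ of $\Dqc(X)$ \cite{BV}.
Since $X$ is regular and separated, we may take $\cG$ to be a bounded complex of vector bundles. Put
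$$\Lambda=\RHom_X(\cG,\cG),\qquad L=\RHom_X(\cG,\cG\otimes_{\cO_X}\omega^{-1}),$$
computed by \v Cech complexes for a finite affine cover.

We identify $\Lambda$-modules with objects of $\Dqc(X)$, and $\Lambda$-bimodules with objects of $\Dqc(X\times X)$; see \cite{To,BFN}.
If $\Delta$ is the diagonal embedding, then $L=\Delta_*\omega^{-1}$ and $\HH(\Lambda,W)=\mathrm R\Gamma(X,\Delta^*W)$.
Since $\Delta^!W\simeq\Delta^*W\otimes_{\cO_X}\omega^{-1}[-n]$, there is an isomorphism
\begin{equation}\label{smooth}
\HH_0(\Lambda,W)\cong\Hom(L[-n],W),
\end{equation}
natural in the bimodule $W$. From here on we put
$$C=\Lambda\otimes S,\qquad M=L\otimes N.$$
These need not be connective, so (T4) does not apply to them directly.

\begin{lemma}\label{admissible}
The pair $(C,M)$ is admissible.
\end{lemma}

\begin{proof}
For $J\subset\{0,\dots,n\}$, consider the quasi-coherent $\cO_X$-algebra $\cA_J=\cO_X\otimes A_J$ and its trivial square-zero extension
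$$\cA'_J=\cA_J\oplus(\omega^{-1}\otimes IA_J).$$
Let $\cB$ stand for $\cA$ or $\cA'$.
For $-1\leq j\leq n$ and $J\subset\{j+1,\dots,n\}$, let $\cD_j(\cB_J)$ be the category of $j$-torsion objects in the derived category of quasi-coherent $\cB_J$-modules.

This category is generated by the compact object
\begin{equation}\label{generator}
(\cG\otimes P_j)\otimes_{\cO_X\otimes A}\cB_J.
\end{equation}
Indeed, suppose that $V\in\cD_j(\cB_J)$ is right orthogonal to it.
Then $\RHom_X(\cG,V)$ is a $j$-torsion complex of $A$-modules which is right orthogonal to $P_j$.
Hence it is zero, and so is $V$.

For $j\geq0$, inverting $t_j$ gives a localization sequence
$$\cD_j(\cB_J)\to\cD_{j-1}(\cB_J)\to\cD_{j-1}(\cB_{J\cup\{j\}}).$$
By \cite[Theorem 2.1]{Ne}, the subcategories $\cD^c$ of compact objects form an exact sequence up to direct summands.
These sequences are compatible with base change along $\cA'_J\to\cA_J$.

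We claim that $\Kinv(\cD^c_j(\cA'_J))\to\Kinv(\cD^c_j(\cA_J))$ is an equivalence, and that $\THH$ of both categories is bounded below.
Let $j=-1$.
Localizing invariants satisfy Zariski descent on $X$ (\cite{TT}, \cite[Appendix A]{CMNN}), so a finite affine cover reduces us to the case where $X$ is affine.
Then $\cA'_J\to\cA_J$ is a square-zero extension of ordinary rings.
So (T4) applies, and $\THH$ is connective.
The localization sequences now give the claim for all $j$ by induction.

Finally, take $j=n$ and $J=\emptyset$.
The derived endomorphism algebra of \eqref{generator} is $C$ for $\cB=\cA$, and is $C\oplus M$ for $\cB=\cA'$.
The lemma follows by Morita invariance.
\end{proof}

We can now prove the key proposition.
For a perfect $C$-module $E$, we regard $E\otimes_SE^\vee$ as a $\Lambda$-bimodule, with the left action on $E^\vee$ and the right action on $E$.

\begin{proposition}\label{key}
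There is a perfect $C$-module $E$ such that the $\Lambda$-bimodule $L[-n]$ is a direct summand of $E\otimes_SE^\vee$.
\end{proposition}

\begin{proof}
By Lemma~\ref{retract}, there are maps of $H$-modules
$$k[-n-1]\xrightarrow{\ \alpha\ }\THH(S,N)\xrightarrow{\ \beta\ }k[-n-1]$$
with $\beta\alpha=\id$.
By (T1), $\beta$ factors through a $k$-linear map $\bar\beta\colon\HH(S,N)\to k[-n-1]$.
Tensoring with $\THH(\Lambda,L)$ over $H$, we obtain maps of $H$-modules
\begin{multline*}
\HH(\Lambda,L)[-n-1]\xrightarrow{\ 1\otimes\alpha\ }\THH(C,M)\\
\longrightarrow\HH(C,M)\xrightarrow{\ 1\otimes\bar\beta\ }\HH(\Lambda,L)[-n-1]
\end{multline*}
whose composite is the identity.

Let $u\in\HH_n(\Lambda,L)=\HH_0(\Lambda,L[-n])$ correspond to the identity of $L[-n]$ under \eqref{smooth}.
Put $a=(1\otimes\alpha)(u)\in\THH_{-1}(C,M)$.
Since $H$ acts on $\HH(\Lambda,L)$ through $k$, we have $\sigma u=0$, and so $\sigma a=0$.
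By Lemmas~\ref{realize} and~\ref{admissible}, there are a perfect $C$-module $E$ and a morphism $\xi\colon E\to E\otimes_CM[1]$ with
$$(1\otimes\bar\beta)[\xi]=u.$$

For a $C$-bimodule $W$, the complex $\HH(S,W)$ is a $\Lambda$-bimodule, and $\HH(C,W)=\HH(\Lambda,\HH(S,W))$ naturally in $W$.
Applying $\HH(S,-)$ to $e_\xi$, and then applying $\bar\beta$, we get a morphism of $\Lambda$-bimodules
$$r\colon E\otimes_SE^\vee\longrightarrow L\otimes\HH(S,N)[1]\longrightarrow L[-n].$$
By construction, $\HH_0(\Lambda,r)$ sends $\id_E$ to $(1\otimes\bar\beta)[\xi]=u$, up to a sign coming from the shifts.
By \eqref{smooth}, this means that $r$ has a section.
\end{proof}

We are ready to prove the main theorem.

\begin{theorem}\label{main}
Let $X$ be a smooth connected separated scheme of finite type and of dimension $n\geq2$ over an algebraically closed field $k$ of characteristic $p>0$.
Then $\Db(X)=\langle G\rangle_{n+1}$ for some object $G$.
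\end{theorem}

\begin{proof}
Let $E$ be as in Proposition~\ref{key}, and consider the $\Lambda\otimes A$-module $\bar E=E\otimes_SP$.
It is perfect over $\Lambda$, since $E$ is perfect over $C$ and $C\otimes_SP=\Lambda\otimes P\simeq\Lambda$.
For a $\Lambda$-module $F$, define a complex of left $A$-modules by
$$V(F)=P^\vee\otimes_S(F\otimes_\Lambda E^\vee).$$
Since $P\otimes_AP^\vee=S$, Proposition~\ref{key} shows that $F\otimes_\Lambda L[-n]$ is a direct summand of
$$E\otimes_S(F\otimes_\Lambda E^\vee)\simeq\bar E\otimes_AV(F).$$

We claim that there is an integer $e\geq1$, independent of $F$, such that $y^e$ kills the cohomology of $V(F)$.
Consider the left $C$-modules which have this property when they are used in place of $E^\vee$.
They form a thick subcategory, because the exponents add in a triangle.
For the module $C$ itself we get the complex $F\otimes P^\vee$.
The cohomology of $P^\vee$ is one-dimensional, as $t_0,\dots,t_n$ is a regular sequence of normal elements, and so it is killed by $y$.
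Since $E^\vee$ is perfect, the claim follows. Put
$$G=\bigoplus_{a=1}^{e}\bar E\otimes_RR/(y^a).$$
Each summand is the cone of an endomorphism of the perfect $\Lambda$-module $\bar E$, so $G\in\Db(X)$.

For $J\subset\{1,\dots,n\}$, put $z_J=\prod_{i\in J}z_i$, and regard $Rz_J\subset A$ as an $R$-bimodule.
There is a complex of $A$-bimodules
\begin{equation}\label{koszul}
0\to W_n\to\dots\to W_0\to A\to0,\qquad W_j=\bigoplus_{|J|=j}A\otimes_RRz_J\otimes_RA.
\end{equation}
For $J=\{i_1<\dots<i_j\}$, its differential sends $1\otimes z_J\otimes1$ to
$$\sum_{s=1}^j(-1)^{s-1}\bigl(z_{i_s}\otimes z_{J\setminus\{i_s\}}\otimes1-1\otimes z_{J\setminus\{i_s\}}\otimes z_{i_s}\bigr).$$
As a complex of left $R$-modules, \eqref{koszul} is the tensor product of $R$ with the Koszul bimodule resolution of $k[z_1,\dots,z_n]$. So it is exact.

Therefore $\bar E\otimes_AV(F)$ has a filtration with $n+1$ graded pieces
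$$\bigoplus_{|J|=j}\bar E\otimes_R\bigl(Rz_J\otimes_RV(F)\bigr)[j],\qquad0\leq j\leq n.$$
The complex $Rz_J\otimes_RV(F)$ is $V(F)$ with its $R$-action twisted by an automorphism, so $y^e$ kills its cohomology.
By Lemma~\ref{orbits}, it is a direct sum of shifts of the modules $R/(y^a)$ with $a\leq e$.
Thus every graded piece lies in $\langle\Add G\rangle_1$, and
$$F\otimes_\Lambda L[-n]\in\langle\Add G\rangle_{n+1}.$$
The functor $-\otimes_\Lambda L[-n]$ is the autoequivalence $-\otimes_{\cO_X}\omega^{-1}[-n]$.
Hence $\Dqc(X)=\langle\Add G\rangle_{n+1}$, and Proposition~\ref{compact} completes the proof.
\end{proof}

We deduce Orlov's conjecture over any field of positive characteristic.

\begin{corollary}\label{orlov}
If $X$ is a smooth separated scheme of finite type over a field $k$ of positive characteristic, then $\dim\Db(X)=\dim X$.
\end{corollary}

\begin{proof}
Put $n=\dim X$. By Proposition~\ref{lower}, it suffices to show that $\dim\Db(X)\leq n$.
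Let $\bar k$ be an algebraic closure of $k$.
Each connected component of $X_{\bar k}$ is a point, or is covered by Theorem~\ref{curves} or Theorem~\ref{main}.
So $\Db(X_{\bar k})=\langle G\rangle_{n+1}$ for some $G$.

The object $G$ is the pullback of some $G_1\in\Db(X_{k_1})$ with $k_1/k$ finite.
Let $G_0\in\Db(X)$ be the direct image of $G_1$, and let $f\colon X_{\bar k}\to X$ be the projection.
Then $f_*G$ is a direct sum of copies of $G_0$.
Any $F\in\Db(X)$ is a direct summand of $f_*f^*F$, which lies in $\langle\Add G_0\rangle_{n+1}$.
By Proposition~\ref{compact}, $F\in\langle G_0\rangle_{n+1}$.
\end{proof}

The equality also holds for some singular schemes.

\begin{corollary}\label{singular}
Let $X$ be a reduced separated scheme of finite type over a field of positive characteristic.
Suppose that there is a proper morphism $f\colon Y\to X$, with $Y$ smooth and $\dim Y=\dim X$, such that $\cO_X\to f_*\cO_Y$ splits in the derived category.
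Then $\dim\Db(X)=\dim X$.
\end{corollary}

\begin{proof}
Let $F\in\Db(X)$. By the projection formula, $F\to f_*f^*F$ has a retraction.
Since $f_*$ has finite cohomological dimension, $\Hom(f_*\tau^{<-m}f^*F,F)=0$ for large $m$.
So the retraction factors through $f_*\tau^{\geq-m}f^*F$.
Thus $F$ is a direct summand of the direct image of an object of $\Db(Y)$, and $\dim\Db(X)\leq\dim\Db(Y)$.
Now apply Corollary~\ref{orlov} and Proposition~\ref{lower}.
\end{proof}

For example, this applies to the quotient of a smooth quasi-projective variety by a finite group of order prime to $p$.

\begin{remark}
The proof uses positive characteristic through (T2) and Lemma~\ref{theta}, and it does not address characteristic zero.
It is also not effective: the module $E$ comes from a class in $K_0$, and we obtain no bound for the exponent $e$ or for the size of $G$.
\end{remark}

\begin{thebibliography}{CMNN}

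\bibitem[BC]{BC} S.~Bai and L.~C\^ot\'e, {\it On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov}, arXiv:2110.10663.

\bibitem[BF]{BF} M.~Ballard and D.~Favero, {\it Hochschild dimensions of tilting objects}, Int. Math. Res. Not. (2012).

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero and L.~Katzarkov, {\it A category of kernels for equivariant factorizations, II: further implications}, J. Math. Pures Appl. {\bf 102} (2014).

\bibitem[BFN]{BFN} D.~Ben-Zvi, J.~Francis and D.~Nadler, {\it Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[Bl]{Bl} S.~Bloch, {\it On the tangent space to Quillen $K$-theory}, in: Algebraic $K$-theory I, Lecture Notes in Math. {\bf 341}, Springer, 1973.

\bibitem[BGT]{BGT} A.~Blumberg, D.~Gepner and G.~Tabuada, {\it A universal characterization of higher algebraic $K$-theory}, Geom. Topol. {\bf 17} (2013).

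\bibitem[BM]{BM} A.~Blumberg and M.~Mandell, {\it Localization theorems in topological Hochschild homology and topological cyclic homology}, Geom. Topol. {\bf 16} (2012).

\bibitem[BV]{BV} A.~Bondal and M.~Van den Bergh, {\it Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. {\bf 3} (2003).

\bibitem[CMNN]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, {\it Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. {\bf 22} (2020).

\bibitem[DGM]{DGM} B.~I.~Dundas, T.~Goodwillie and R.~McCarthy, {\it The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem[DM]{DM} B.~I.~Dundas and R.~McCarthy, {\it Stable $K$-theory and topological Hochschild homology}, Ann. of Math. {\bf 140} (1994).

\bibitem[FH]{FH} D.~Favero and J.~Huang, {\it Rouquier dimension is Krull dimension for normal toric varieties}, Eur. J. Math. {\bf 9} (2023).

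\bibitem[GG]{GG} M.~Green and P.~Griffiths, {\it On the tangent space to the space of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Stud. {\bf 157}, Princeton, 2005.

\bibitem[HHL]{HHL} A.~Hanlon, J.~Hicks and O.~Lazarev, {\it Resolutions of toric subvarieties by line bundles and applications}, arXiv:2303.03763.

\bibitem[HM]{HM} L.~Hesselholt and I.~Madsen, {\it On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology {\bf 36} (1997).

\bibitem[LT]{LT} M.~Land and G.~Tamme, {\it On the $K$-theory of pullbacks}, Ann. of Math. {\bf 190} (2019).

\bibitem[La]{La} P.~Lank, {\it Krull dimension is a Fourier--Mukai invariant}, arXiv:2611.41136.

\bibitem[LP]{LP} P.~Lank and F.~Peng, {\it Remarks on diagonal dimension for algebraic stacks}, arXiv:2605.13416.

\bibitem[Lo]{Lo} J.-L.~Loday, {\it Cyclic homology}, second edition, Springer, 1998.

\bibitem[Ma]{Ma} A.~Mathew, {\it Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. {\bf 24} (2020).

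\bibitem[Ne]{Ne} A.~Neeman, {\it The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992).

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, {\it On topological cyclic homology}, Acta Math. {\bf 221} (2018).

\bibitem[Ol]{Ol} N.~Olander, {\it The Rouquier dimension of quasi-affine schemes}, arXiv:2108.12005.

\bibitem[Or]{Or} D.~Orlov, {\it Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. {\bf 9} (2009).

\bibitem[PW]{PW} T.~Pirashvili and F.~Waldhausen, {\it Mac Lane homology and topological Hochschild homology}, J. Pure Appl. Algebra {\bf 82} (1992).

\bibitem[Pi]{Pi} D.~Pirozhkov, {\it Rouquier dimension of some blow-ups}, arXiv:1908.08283.

\bibitem[Ro]{Ro} R.~Rouquier, {\it Dimensions of triangulated categories}, J. K-Theory {\bf 1} (2008).

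\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, {\it Higher algebraic $K$-theory of schemes and of derived categories}, in: The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[To]{To} B.~To\"en, {\it The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. {\bf 167} (2007).

\bibitem[Yo]{Yo} M.~Yoshiwaki, {\it On selfinjective algebras of stable dimension zero}, Nagoya Math. J. {\bf 203} (2011).

\end{thebibliography}

\end{document}
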